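\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{thm}{Theorem}
\numberwithin{equation}{section}

\newcommand{\co}{\colon\thinspace}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\oo}{\mathfrak o}
\newcommand{\G}{\mathcal G}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\cs}{cs}

\begin{document}

\title{Good boundary links of large topological genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct good boundary links of arbitrarily large topological $4$-genus. More precisely, there is a good boundary link whose $m$-fold split union is slice only in $4$-manifolds with second Betti number (mod $5$) at least $m/1082$. No condition is imposed on the fundamental group of the slice complement. Thus $4$-dimensional surgery for free groups fails by an unbounded amount, even when only a homological solution is sought. The proof combines a Chern--Simons obstruction in a fixed characteristic with a virtual fibering theorem. As an application, the genus is unbounded on split unions of the links associated with universal surgery models, including the $1/2$-$\pi_1$-null ones.
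\end{abstract}

\maketitle

\section{Introduction}

Topological surgery in dimension four rests on the disk embedding theorem, and so it depends on the fundamental group. Freedman proved that theorem for the trivial group \cite{F0} and for elementary amenable groups \cite{F1}. It was extended to groups of subexponential growth in \cite{FT, KQ}, and recently to all amenable groups in \cite{K2}. In the other direction, preprints of OpenAI announce that it fails for nonabelian free groups \cite{O1, O2}, and that some $4$-dimensional Poincar\'e duality group has no manifold model \cite{O3}.

For free groups, surgery is a problem about links. A boundary link is {\em good} if the map from its group to the free group, defined by disjoint Seifert surfaces, has perfect kernel. The zero-framed surgery on such a link is the boundary of a surgery problem with vanishing Wall obstruction, and a solution is a slice complement with free fundamental group \cite{FQ}. Many good boundary links are slice \cite{FT1, CKP}, and all of them lie in every term of the solvable filtration \cite{K1}.

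If surgery fails, one would like to know by how much. There are two natural concessions: giving up control of the fundamental group, and allowing a bounded amount of second homology. We show that the two together are not enough.

A link is {\em slice in} a closed $4$-manifold $N$ if its components bound disjoint locally flat disks in the complement of an open ball in $N$. Its {\em genus} $g_4$ is the least total genus of disjoint, locally flat, oriented surfaces in $D^4$, one for each component. All $4$-manifolds are topological, and $b_2$ denotes the second Betti number with coefficients in ${\mathbb F}_5$.

\begin{thm} \label{main} \sl
There is a $23$-component good boundary link $L$ such that the split union $L_m$ of $m$ copies of $L$ has the following properties.
\begin{enumerate}
\item If $L_m$ is slice in a closed oriented $4$-manifold $N$, then $b_2(N)\geq m/1082$.
\item $g_4(L_m)\geq m/2164$.
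\item If the zero-framed surgery on $L_m$ bounds a compact oriented $4$-manifold $W$, with $H_1(\partial W)\to H_1(W)$ an isomorphism, then $b_2(W)\geq m/1082$.
\end{enumerate}
\end{thm}

In particular, no closed oriented $4$-manifold slices all good boundary links, and no fixed number of blow-ups or $S^2\times S^2$ summands makes all unobstructed surgery problems solvable.

The constants have not been optimized, but the linear rate is the correct one. Indeed, joining the Seifert surfaces of a $k$-component good boundary link by bands gives a knot with Alexander polynomial one, which is slice \cite{FQ}. So the link bounds a connected planar surface in $D^4$. Surgery on $k-1$ circles in this surface slices the link in a manifold with $b_2=2k-2$.

The proof starts from the strategy of \cite{O1, O2}. The following ideas are taken from those papers: cutting along $3$-manifolds with torus boundary, imposing triple commutator relations, encoding the cuts by Chern--Simons potentials whose sum lies in the square of an ideal, correcting the resulting formal graph, and truncating differential forms by $p$-th powers. None of their results is assumed.

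Three further ingredients are needed. First, the prime $p$ in \cite{O1, O2} is chosen after the hypothetical solution, while the loss caused by $H_2$ in our estimate is proportional to $p$. We therefore construct potentials directly in characteristic $5$, using the Lie algebra $\mathfrak{sl}_2({\mathbb F}_5[z]/z^5)$. Second, we measure the obstruction by divisibility in a lattice over a power series ring, so that the contributions of disjoint relations add up. Third, a slice complement need not map to a graph in the required way, so the cuts need not exist. Using Kielak's fibering theorem \cite{Ki}, we produce them in large pieces of a covering space, at negligible cost.

The absence of hypotheses on $\pi_1$ also makes it easy to pass to other links. Theorem \ref{universal} shows that $g_4$ is unbounded on split unions of the Whitehead doubles which describe the classical universal surgery models, and likewise for the $1/2$-$\pi_1$-null models of Freedman and Krushkal \cite{FK}.

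Sections \ref{potentials} and \ref{lattices} contain the algebra. In section \ref{walls} we define $L$ and prove the estimate in the presence of cuts. Theorem \ref{main} is proved in section \ref{proof}, and universal models are the subject of section \ref{models}.

\section{Potentials in characteristic $5$} \label{potentials}

Set $p=5$ and $\Bbbk={\mathbb F}_p$. A {\em formal manifold} is the formal spectrum of a power series ring over $\Bbbk$ in finitely many variables. The letter $R$ stands for a complete noetherian local $\Bbbk$-algebra with residue field $\Bbbk$, and $\m$ for the maximal ideal of the ring under discussion.

Let $A=\Bbbk[z]/(z^p)$ and $\g=\mathfrak{sl}_2(A)$, so that $\dim\g=15$. Let $B(X,Y)$ be the coefficient of $z^{p-1}$ in ${\rm tr}(XY)$. This is a nondegenerate invariant form on $\g$. The derivations $\partial=d/dz$ and $E=z\,\partial$ satisfy
\begin{equation} \label{derivations}
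\begin{split}
B(\partial X,Y)+B(X,\partial Y)&=0,\\
B(EX,Y)+B(X,EY)&=-B(X,Y).
\end{split}
\end{equation}
Let $\G(R)$ be the kernel of $SL_2(R\otimes A)\to SL_2(A)$. It is a formal group, and the traceless part of a matrix gives coordinates $\G(R)\cong\g\otimes\m$. In these coordinates $E$ is a linear diagonal vector field.

A homomorphism $\rho\co\pi\to\G(R)$ determines a $1$-cocycle $e(\gamma)=E\rho(\gamma)\cdot\rho(\gamma)^{-1}$ with values in $\g\otimes R$. If $J\subset R$ is an ideal with $J^2=0$, and $\rho$ takes values in $\G(R/J)$, then the obstruction to lifting $\rho$ to $\G(R)$ is a class $o\in H^2(\pi;\g\otimes J)$. For a closed oriented $3$-manifold $M$ mapping to $B\pi$ put
\[
\cs(\rho,M)=\pm\langle B(e\cup o),[M]\rangle\in J,
\]
with a universal sign fixed in the proof of lemma \ref{potential}. This depends only on the class of $M$ in $H_3(\pi)$, and it is additive in that class.

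Call a differential form $\omega$ {\em homogeneous} if $L_E\omega=-\omega$. A closed homogeneous form is exact, since $\omega=-d\iota_E\omega$. This observation takes the place of the Poincar\'e lemma.

\begin{lemma} \label{darboux} \sl
Let $\Omega$ be a homogeneous symplectic form on a formal manifold with a linear diagonal vector field $E$, and let $\Omega_0$ be its constant term. There is an $E$-equivariant automorphism, tangent to the identity, which pulls $\Omega$ back to $\Omega_0$. It may be chosen either
\begin{enumerate}
\item[(i)] to preserve given coordinate subspaces which are Lagrangian for $\Omega$, or
\item[(ii)] to fix pointwise a coordinate subspace $\{r=0\}$ on which $\Omega$ and $\Omega_0$ have the same pull-back.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\omega$ be the lowest order term of $\Omega-\Omega_0$, and let $\eta=\iota_E\omega$, so that $d\eta=-\omega$. Define the vector field $X$ by $\iota_X\Omega_0=\eta$. The substitution $v\mapsto v+X(v)$ is equivariant and removes $\omega$. Iterate this step.

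The pull-back of $\eta$ to each of the given subspaces is zero. In case (i) this says that $X$ is tangent to them. In case (ii) first subtract $d(\sum r_i\,\eta_i|_{r=0})$ from $\eta$, where $\eta_i$ is the coefficient of $dr_i$. Then $X$ vanishes on $\{r=0\}$.
\end{proof}

We use a primitive of Goldman's symplectic form. Let $\Pi_g$ be the free group on $a_1,b_1,\ldots,a_g,b_g$, and let $c_g$ be a normalized bar $2$-chain in $\Pi_g$ with boundary $\prod[a_i,b_i]$. On $S_g=\Hom(\Pi_g,\G)=\G^{2g}$ there is a cocycle $\theta(\gamma)=d\rho(\gamma)\cdot\rho(\gamma)^{-1}$, whose values are $\g$-valued $1$-forms. Set
\[
\lambda_g=B(e\cup\theta)(c_g).
\]
By (\ref{derivations}), this $1$-form is homogeneous, and the constant term of $d\lambda_g$ is the nondegenerate form $\pm\sum B(da_i\wedge db_i)$. Two more properties follow from the vanishing of $H_2$ of free groups.
\begin{itemize}
\item If a homomorphism from $\Pi_g$ to a free group $\Pi$ kills $\prod[a_i,b_i]$, then $\lambda_g$ pulls back to zero on $\Hom(\Pi,\G)$.
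\item On $\{b_1=\dots=b_{g-1}=1\}$ the form $\lambda_g$ is the pull-back of $\lambda_1$ by $(a_g,b_g)$.
\end{itemize}

Write $(\alpha,\beta)$ for the generators of $\Pi_1$. Using lemma \ref{darboux}(i), fix once and for all coordinates $(x,y)\in\g\times\g^*$ on $S_1$ such that
\[
d\lambda_1=d(y\,dx),\qquad \{\alpha=1\}=\{x=0\},\qquad \{\beta=1\}=\{y=0\}.
\]
To first order, $x$ is the coordinate of $\alpha$, and $\pm y$ is $B$-dual to the coordinate of $\beta$.

Now let $Y$ be a compact connected oriented $3$-manifold whose boundary is a torus with basis $\alpha,\beta$, where $\alpha\neq0$ in $H_1(Y;\Bbbk)$. Let $Y(\alpha)$ and $Y(\beta)$ be the Dehn fillings which kill $\alpha$ and $\beta$. The curve $\beta$ is oriented as in the proof below.

\begin{lemma} \label{potential} \sl
There are a formal manifold $V$ with coordinates $(x,u)$ and a function $F\in\m^2$ on $V$ with the following properties.
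\begin{enumerate}
\item[(a)] $\Hom(\pi_1Y,\G)$ is the subscheme $\{\partial_uF=0\}$, and the holonomies of $(\alpha,\beta)$ have coordinates $(x,\partial_xF)$. The quadratic part of $F$ involves only $x$, and the tangent space of $V$ is $H^1(Y;\g)$.
\item[(b)] Let $J^2=0$, and let $v\in V(R)$ satisfy $\partial_uF(v)\in J$, so that $v$ defines $\rho\co\pi_1Y\to\G(R/J)$. If $\partial_xF(v)\in J$ then $F(v)=\cs(\rho,Y(\beta))$. If $x(v)=0$ then $F(v)=\cs(\rho,Y(\alpha))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Split $Y$ along a surface $\Sigma$ into a handlebody $H$ and a compression body. Choose positively oriented standard generators for $\Sigma=\partial H$, so that $b_1,\ldots,b_{g-1}$ bound disks in the compression body and $(a_g,b_g)=(\alpha,\beta)$. By lemma \ref{darboux}(ii) there are coordinates $(q,r,x,y)$ on $S_g$ such that $\{r=0\}=\{b_1=\dots=b_{g-1}=1\}$, the functions $x,y$ are the fixed ones on this subspace, and
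\[
\lambda_g=r\,dq+y\,dx+dh
\]
with $h$ homogeneous. The subspaces $\{r=x=0\}$ and $\{r=y=0\}$ are the representation spaces of the handlebodies complementary to $H$ in $Y(\alpha)$ and $Y(\beta)$. On them $\lambda_g=0$, so $dh=0$, so $h=0$.

The submanifold $\mathcal L=\Hom(\pi_1H,\G)$ is Lagrangian, and $\lambda_g$ vanishes on it. Put $Q=(q,x)$ and $P=(r,y)$. There is a partition of the indices, $Q=(Q',Q'')$ and $P=(P',P'')$, such that $(Q',P'')$ are coordinates on $\mathcal L$. Let $S(Q',P'')$ be the restriction of $-h-P''Q''$ to $\mathcal L$, and define
\[
F(Q,\tau)=S(Q',\tau)+\tau Q'',\qquad u=(q,\tau).
\]
Since $dS=P'dQ'-Q''dP''$, the formula $P=\partial_QF$ identifies $\{\partial_\tau F=0\}$ with $\mathcal L$, and $F=-h$ there. Hence $\{\partial_uF=0\}=\mathcal L\cap\{r=0\}=\Hom(\pi_1Y,\G)$.

To prove (b), change the coordinates $Q''$ of $v$ by elements of $J$ to reach a point $\rho_1=(q,r,x,y)$ of $\mathcal L(R)$. Let $\Delta x$ be the change in $x$. Since $r\in J$, we have $-h(\rho_1)=F(v)+y\,\Delta x$. In the first case $y\in J$; put $\rho_2=(q,0,x,0)$. In the second case $x=\Delta x$; put $\rho_2=(q,0,0,y)$. Then $\rho_1-\rho_2$ is a $J$-valued tangent vector, and in both cases
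\[
\lambda_g(\rho_1-\rho_2)=y\,\Delta x+h(\rho_1)=-F(v).
\]
The points $\rho_1,\rho_2$ are lifts of $\rho$ on the two handlebodies of the filled manifold. Their difference is a class $\nu\in H^1(\Sigma;\g\otimes J)$ whose Mayer--Vietoris coboundary is $\pm o$. The left side above is $\langle B(e\cup\nu),[\Sigma]\rangle$, so it equals the value of $B(e\cup o)$ on the filled manifold, up to a universal sign. This proves (b).

Finally, take a maximal set of $u$-coordinates, after a linear change, on which the Hessian is nondegenerate. Eliminate them by solving the corresponding equations $\partial_uF=0$. This preserves all that has been proved, and now the $uu$-block of the Hessian is zero. The $ux$-block is zero too, because $x$ maps the tangent space $H^1(Y;\g)$ of $\{\partial_uF=0\}$ onto $\g$.
\end{proof}

The operators $\ad X$, $X\in\g$, generate the algebra ${\rm End}(\mathfrak{sl}_2)\otimes A$, and $z,\partial$ generate ${\rm End}(A)$. Therefore
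\begin{equation} \label{irreducible}
\text{the operators $\ad X$ and $\partial$ generate ${\rm End}_\Bbbk(\g)$.}
\end{equation}
Each of these operators gives an equation on the boundary torus.

\begin{lemma} \label{torus} \sl
Let $\delta$ be $\partial$ or some $\ad X$. There is a polynomial $\mu_\delta(x,y)$, vanishing for $x=0$ and for $y=0$, with bilinear part $y(\delta x)$, such that $\mu_\delta(x,\partial_xF)$ lies in the ideal generated by $\partial_uF$ and the $p$-th powers of the coordinates.
\end{lemma}

\begin{proof}
Let $\hat\g=\g\oplus\Bbbk$ be the central extension defined by the cocycle $B(X,\partial Y)$. Let $\mathsf e,\mathsf f,\mathsf h$ be the usual basis of $\mathfrak{sl}_2$. On $\hat\g$ one has $(\ad\mathsf h)^p=\ad\mathsf h$, and $(\ad X)^p=0$ for the other basis elements $\mathsf ez^j,\mathsf fz^j,\mathsf hz^j$ and for the center. By Jacobson's criterion \cite[Chapter V]{J}, $\hat\g$ is restricted, with zero $p$-operation on the center, and $\hat\g\to\g$ is a restricted map.

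Restricted Lie algebras are equivalent to group schemes of height one \cite[II, \S7]{DG}. So if $p$-th powers vanish on the maximal ideal of $R$, we get a central extension $\hat\G(R)\to\G(R)$, natural in $R$. Consider the commutator of lifts of two elements of $\G(R)$. Its coordinates vanish when either element is $1$, and their bilinear parts are the coordinates of the bracket of $\hat\g$. Suitable linear combinations of them are the $\mu_\delta$.

For a representation of $\pi_1Y$, the commutator of lifts of $\alpha$ and $\beta$ is the value of the extension class on $[\partial Y]$. It is trivial because $\partial Y$ bounds. Apply this to the universal representation modulo $p$-th powers.
\end{proof}

\section{Lattices} \label{lattices}

In this section all functions and forms are taken modulo the $p$-th powers of the coordinates. The de Rham cohomology $H(v)$ in the variables $v=(v_1,\ldots,v_n)$ is then the exterior algebra on the Cartier classes $[v_i^{p-1}dv_i]$. We also allow {\em parameters} $t$, which are not differentiated. With $O_t=\Bbbk[t]/(t_i^p)$, the cohomology becomes $O_t\otimes H(v)$.

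For $a,b\in\m$ one has $(ab)^{p-1}d(ab)=0$. This has two consequences. First, the map $\phi\mapsto[\phi^{p-1}d\phi]$ on $\m$ is additive, as one sees by differentiating the integral polynomial $((\phi+\psi)^p-\phi^p-\psi^p)/p$. It kills products and parameters, so
\begin{equation} \label{cartier}
[\phi^{p-1}d\phi]\ \text{depends only on the linear part of $\phi$ in $v$.}
\end{equation}
Second, let $\oo=\Bbbk[[\hbar]]$ and $K=\Bbbk((\hbar))$. For $f\in\m^2$ there is a unique function $e^{f/\hbar}$ over $K$ with constant term $1$ and $d\,e^{f/\hbar}=e^{f/\hbar}df/\hbar$; in this formula the parameters are differentiated too. For a product it is given by
\begin{equation} \label{exp}
e^{ab/\hbar}=\sum_{i<p}\frac{(ab)^i}{i!\,\hbar^i},
\end{equation}
and in general it is a product of such factors. By uniqueness, the exponential takes sums to products and commutes with substitutions.

Define $\Lambda(f)\subset O_t\otimes H(v)\otimes K$ to be the set of classes of closed forms $e^{f/\hbar}\sigma$, where $\sigma$ has coefficients in $\oo$. Equivalently, $\Lambda(f)$ is the cohomology, modulo torsion, of the differential $\hbar d+df\wedge$ on forms over $\oo$. So it is a lattice of full rank. For functions of separate variables and parameters, the K\"unneth theorem over $\oo$ gives
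\begin{equation} \label{kunneth}
\Lambda(f_1+f_2)=\Lambda(f_1)\otimes\Lambda(f_2).
\end{equation}
These lattices are graded by the degree of forms, so Koszul signs never affect membership in them.

Let $F(x,u)$ be as in lemma \ref{potential}. Regard $x$ as a parameter, and put $H=H(u)\otimes K$. The lattice $\Lambda(\pm F)\subset O_x\otimes H$ is stable under the operators $x_i$ and $y_i=\pm\hbar\,\partial/\partial x_i$. Indeed, on the forms $\sigma$ the operator $y_i$ acts as $\partial F/\partial x_i\pm\hbar\,\partial/\partial x_i$. Let ${\rm top}(x)=\prod x_i^{p-1}$. The rule $\phi\otimes v\mapsto\phi(y)\,{\rm top}(x)\otimes v$, with $y=-\hbar\,\partial_x$, identifies $O_y\otimes H$ with $O_x\otimes H$. Using this identification for the second lattice, set
\[
\Lambda_\alpha=\Lambda(F)\subset O_x\otimes H,\qquad \Lambda_\beta=\Lambda(-F)\subset O_y\otimes H.
\]
They are modules over $O_x$ and $O_y$ respectively.

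Let $\langle v,v'\rangle$ be the coefficient of the top class in the product of $v,v'\in H$. Taking in addition the coefficient of ${\rm top}(x)$ gives an $\oo$-valued pairing of $\Lambda(F)$ with $\Lambda(-F)$, since the exponentials cancel. After integration by parts it reads
\begin{equation} \label{pairing}
\Big\langle \sum_a x^a\otimes v_a,\ \sum_a y^a\otimes v'_a\Big\rangle=\sum_a a!\,\hbar^{|a|}\langle v_a,v'_a\rangle,
\end{equation}
where $a$ runs over multi-indices.

Elements of $\Lambda_\beta$ will be obtained from the function $wy-F(w,u)$, in which $w,u$ are variables and $y$ is a parameter.

\begin{lemma} \label{fourier} \sl
There is a $K$-linear map $H(w)\otimes O_y\otimes H\to O_y\otimes H$ which takes $\Lambda(wy-F)$ into $\Lambda_\beta$, and takes $[{\rm top}(w)\,dw_1\cdots dw_{15}]\otimes\Xi$ to $\Xi$.
\end{lemma}

\begin{proof}
Given a form $\omega$, write the coefficient of $dw_1\cdots dw_{15}$ in $e^{-wy/\hbar}\omega$ as $\sum y^a\omega_a$. Send $\omega$ to $\sum(-\hbar\,\partial_w)^a\omega_a$, and rename $w$ as $x$. The last substitution kills the images of the operators $\partial/\partial w_i+y_i/\hbar$, so this is a chain map, up to sign. It preserves integrality because $\hbar\,\partial_w$ does. The second assertion follows from $e^{-wy/\hbar}\,{\rm top}(w)={\rm top}(w)$.
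\end{proof}

For $\xi=\alpha,\beta$ let $\Lambda^0_\xi=\{v\in H\co 1\otimes v\in\Lambda_\xi\}$. This is a full lattice in $H$ and a direct summand of $\Lambda_\xi$. The next lemma expresses the fact that $x$ and $y$ cannot both be divisible by $\hbar$.

\begin{lemma} \label{dichotomy} \sl
The pairing on $\Lambda^0_\alpha\times\Lambda^0_\beta$ is a sum $P_\alpha+P_\beta$ of $\oo$-valued bilinear forms with the following property. For all $X\in\g$ and $X'\in\g^*$ there are $\oo$-valued bilinear forms $P_{\alpha,X}$ and $P_{\beta,X'}$ on $\Lambda_\alpha\times\Lambda_\beta$ such that, modulo $\hbar$,
\begin{align*}
P_{\alpha,X}(\phi\otimes v,1\otimes v')&\equiv\partial_X\phi(0)\,P_\alpha(v,v'),\\
P_{\beta,X'}(1\otimes v,\phi'\otimes v')&\equiv\partial_{X'}\phi'(0)\,P_\beta(v,v')
\end{align*}
for all $v\in\Lambda^0_\alpha$, $v'\in\Lambda^0_\beta$ and all $\phi,\phi'$ in the maximal ideals of $O_x,O_y$.
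\end{lemma}

\begin{proof}
Substitute the operators $x,y$, in any order, into a polynomial $\mu_\delta$ from lemma \ref{torus}. Modulo $\hbar$, the result acts on the forms $\sigma$ as multiplication by a function $\sum c_j\,\partial F/\partial u_j$. Contraction with $\pm\sum c_j\,\partial/\partial u_j$ is a null-homotopy of this operator modulo $\hbar$. Hence $\mu_\delta\Lambda_\xi\subset\hbar\Lambda_\xi$.

Put $\mathcal J_\xi=(\m\otimes\Lambda^0_\xi)\cap\hbar\Lambda_\xi$. For $\xi=\alpha$ order $\mu_\delta$ with the $y$'s on the right. On $O_x\otimes\Lambda^0_\alpha$ it then equals $\hbar D_\delta$ modulo $\hbar^2$, where $D_\delta$ is a vector field in $x$ which vanishes at the origin and has linear part $\delta$. It follows that $D_\delta$ preserves $\mathcal J_\alpha$. By (\ref{irreducible}), the image of $\mathcal J_\alpha$ in $(\m/\m^2)\otimes(\Lambda^0_\alpha/\hbar)$ is $(\m/\m^2)\otimes Z_\alpha$ for some subspace $Z_\alpha$. On $O_y\otimes H$ the operator $x$ acts as $\hbar\,\partial_y$, so the same argument gives a subspace $Z_\beta\subset\Lambda^0_\beta/\hbar$.

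Let $v\in Z_\alpha$ and $v'\in Z_\beta$. Choose elements of $\mathcal J_\alpha$ and $\mathcal J_\beta$ with images $x_1\otimes v$ and $y_1\otimes v'$. Their pairing is divisible by $\hbar^2$, and by (\ref{pairing}) it is $\hbar\langle v,v'\rangle$ modulo $\hbar^2$. So $Z_\alpha$ and $Z_\beta$ are orthogonal.

Let ${\rm pr}$ be a projection of $\Lambda^0_\alpha$ onto a summand which lifts $Z_\alpha$, and set
\[
P_\alpha(v,v')=\langle v-{\rm pr}\,v,v'\rangle,\qquad P_\beta(v,v')=\langle {\rm pr}\,v,v'\rangle.
\]
Modulo $\hbar$, the form $P_\xi$ vanishes on $Z_\xi$. Therefore the right sides in the statement vanish on $\mathcal J_\alpha$ and $\mathcal J_\beta$ respectively. So they are well-defined bilinear forms on subspaces of $\Lambda_\alpha/\hbar$ and $\Lambda_\beta/\hbar$. Extend them to these vector spaces, and lift them to $\oo$.
\end{proof}

\section{Walls and links} \label{walls}

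A {\em standard torus} in $S^2\times[-1,1]$ is obtained by adding an unknotted tube to $S^2\times0$. It carries two curves $\alpha,\beta$ which meet once and bound disks on opposite sides. Suppose that a $3$-manifold contains standard tori $T_e$, in disjoint copies of $S^2\times[-1,1]$. Push each curve $\alpha_e,\beta_e$ to the side on which it does not bound. Join it by a fixed path to a base point in that component of the complement of the tori. We call these two based loops the {\em ends} of $T_e$. A {\em choice} is a set consisting of one end of each torus.

\subsection*{The link $L$}
Take a three-component unlink $U$, and add an unknotted tube to each of its spanning disks. In the zero-framed surgery on $U$ these Seifert surfaces close up to three standard tori. They have six ends, which we place in the complement of the Seifert surfaces in $S^3$.

For each of the $20$ sets $\{\xi,\xi',\xi''\}$ of three ends take new parallel copies of the three curves. Plumb thin annuli along $\xi'$ and $\xi''$, after a finger move along their basing paths. This gives a punctured torus whose boundary $\zeta$ represents $[\xi',\xi'']$. In the same way plumb zero-framed annuli along $\xi$ and $\zeta$, to get a punctured torus whose boundary $\gamma$ represents $[\xi,[\xi',\xi'']]$. The twenty constructions take place near disjoint graphs which miss the Seifert surfaces of $U$. Let $L$ be the union of $U$ and the twenty curves $\gamma$.

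By construction $L$ is a boundary link, with Seifert surfaces of genus one. In the Seifert form, the only nonzero entry involving a curve $\zeta$ is its linking number $\pm1$ with one push-off of its partner $\xi$. So in the presentation matrix for the first homology of the free cover, the row and the column of $\zeta$ each contain a single entry, which is a unit. After the twenty pairs $(\xi,\zeta)$ are canceled, what remains is a matrix for the unlink $U$. Thus this homology vanishes, and $L$ and $L_m$ are good boundary links.

\subsection*{The estimate}
Let $W$ be a compact oriented $4$-manifold whose boundary components are connected sums of copies of $S^1\times S^2$; the $3$-sphere is allowed. Suppose that standard tori $T_e\subset\partial W$ bound disjoint, connected, two-sided, locally flat $3$-manifolds $Y_e\subset W$, called {\em walls}. Let $X$ be $W$ cut along the walls. A {\em relation} is a set of three ends $\xi,\xi',\xi''$ with the same base point such that $[\xi,[\xi',\xi'']]$ is null-homotopic in $X$.

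\begin{proposition} \label{estimate} \sl
There is a choice which contains at most $360\,b_2(W)+1$ pairwise disjoint relations.
\end{proposition}

\begin{proof}
Put $b=b_2(W)$. After attaching $1$-handles to $W$ we may assume that $X$ is connected. Name the ends so that $\alpha_e\neq0$ in $H_1(Y_e;\Bbbk)$. With suitable orientations of the walls, the components of $\partial X$ are connected sums of the manifolds $Y_e(\beta_e)$ and $-Y_e(\alpha_e)$, each occurring once, and of copies of $S^1\times S^2$. Let $F_e$ be the function given by lemma \ref{potential}, and set
\[
\Phi=\sum_e F_e(x_e,u_e^+)-F_e(w_e,u_e^-)+w_ey_e .
\]
Here $x,y$ will be parameters, and $u^\pm,w$ variables. Let $\Phi_0(x,u^+,u^-)$ be the restriction of $\Phi$ to $w=0$.

\smallskip
{\em Step 1. Representations of $\pi_1X$.}
Write $\Hom(\pi_1X,\G)$ as the subscheme of a formal manifold $M$ defined by an ideal $I\subset\m^2$. The tangent space of $M$ is $H^1(X;\g)$. Restriction to the two copies of each wall gives functions $x,u^+,u^-$ on this subscheme; lift them to $M$. By lemma \ref{potential}(a), $I$ contains the ideal $I_1$ generated by the pull-backs of the partial derivatives of $\Phi_0$. The class of $\partial X$ in $H_3(\pi_1X)$ is zero, so lemma \ref{potential}(b) with $J=I/I^2$ gives
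\begin{equation} \label{square}
\Phi_0\in I^2.
\end{equation}

Next take $J=I/(I_1+\m I)$. The lifting obstruction is a linear map $J^*\to H^2(\pi_1X;\g)\subset H^2(X;\g)$. It is injective. Indeed, a nonzero functional in its kernel would define a proper extension of the coordinate ring of $\Hom(\pi_1X,\G)$ with a ring section, and this section would be onto since $I\subset\m^2$. The image restricts to zero on $\partial X$, because modulo $I_1$ the functions $x,u^\pm$ define representations of the filled walls. The kernel of $H^2(X;\Bbbk)\to H^2(\partial X;\Bbbk)$ has dimension equal to the rank of the intersection form of $X$, which is at most $b$. Hence $I=I_1+(s)$ for a list $s$ of at most $15b$ functions.

\smallskip
{\em Step 2. A graph.}
The differential of $(x,u^+-u^-)$ is the Mayer--Vietoris map $H^1(X;\g)\to\bigoplus H^1(Y_e;\g)$. Its cokernel has dimension $d\leq15b$. Replace $M$ by a submanifold on which this map is injective and has the same image, and restrict $I$ and $s$ to it. Then add $d$ new coordinates $t$, and add linear functions of $t$ to $x$ and $u^+$, so that $(x,u^+-u^-)$ becomes a coordinate system. Finally add the coordinates $y$. We obtain a submanifold $M'$ of the domain of $\Phi$, on which $w=0$ and $u^-$ is a function of $(x,u^+-u^-)$.

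Let $\partial_n=\partial_{u^+}+\partial_{u^-}$. The directions tangent to $M$, the $t$-directions and the $n$-directions together span all directions in $(x,u^+,u^-)$. By (\ref{square}) and $I\subset\m^2$, the derivatives of $\Phi_0$ along $M$ lie in $\m I$. Nakayama's lemma now gives $I=(\partial_n\Phi_0,\partial_t\Phi_0,s)$ on $M$. Let $s'$ be the list $(s,\ \partial_t\Phi_0|_M,\ t)$, of length $r\leq45b$. Let $v$ be the column $(\partial_n\Phi,\partial_w\Phi)$, restricted to $M'$. Expanding in $t$, we get
\begin{equation} \label{square2}
\Phi|_{M'}\in(\partial_n\Phi,s')^2.
\end{equation}

Note that $\partial_{w_e}\Phi=y_e-\partial_xF_e(0,u_e^-)$ on $M'$. So modulo $(v,s')$ there is a representation of $\pi_1X$ in which the holonomy of the end $\alpha_e$ is given by the point $(x_e,0)$ of $S_1$, and that of $\beta_e$ by the point $(0,y_e)$. Consider a relation whose ends belong to three different tori. Each coordinate of its commutator is a function of the three corresponding parameters, and it lies in $(v,s')$. It vanishes when any one of the three parameters does. Its trilinear term is, up to sign, a coordinate of the double bracket of $\g$. For each such relation fix a coordinate whose trilinear term is nonzero.

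\smallskip
{\em Step 3. Divisibility.}
Suppose that a choice $\sigma$ contains $2l$ disjoint relations. Multiply their functions in pairs to obtain $g_1,\ldots,g_l\in(v,s')^2$. These are functions of the parameters of $l$ disjoint sets of six walls. Introduce further parameters $\epsilon_1,\ldots,\epsilon_l$. By (\ref{square2}), on $M'$
\[
\sum\epsilon_jg_j-\Phi=v^Tc\,v-\sum_{i=1}^r s'_ia_i,
\]
where $a_i\in\m$, and the constant term $c_0$ of the matrix $c$ is supported in the $nn$-block.

Moving $M'$ by a vector $\nu$ in the $(n,w)$-directions adds $v^T\nu+\nu^TC\nu$ to $\Phi$, for some matrix $C$ of power series. By lemma \ref{potential}(a), the constant term of $C$ is supported in the $ww$-block. Put $\nu=Nv$ and consider the equation $N+N^TCN=c$. At the origin it has the solution $N=c_0$, and its derivative in $N$ there is the identity. So it has a formal solution. We obtain a submanifold $M''$, a graph over $(x,y,\epsilon,u^+-u^-)$, on which $w\in\m^2$ and
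\[
\Phi=\sum\epsilon_jg_j+\sum_{i=1}^r s'_ia_i .
\]

Let $\Theta$ be the product of the forms $\phi^{p-1}d\phi$, where $\phi$ runs over the equations expressing $w$ and $u^-$ on $M''$. This form is closed, and it is annihilated by the functions which vanish on $M''$. By (\ref{cartier}), its class is the product of the top class in $w$ and a class
\[
\psi\in\bigotimes_e H(u_e^+)\otimes H(u_e^-).
\]
Here $\psi$ is the product of the Cartier classes of linear forms $u_i^--\ell_i(u^+-u^-)$. We use the same $c_0$ for all choices $\sigma$, so $\psi$ does not depend on $\sigma$. On the diagonal $u^+=u^-$ the class $\psi$ restricts to the top class. Thus
\begin{equation} \label{trace}
\Big(\bigotimes_e\langle\ ,\ \rangle\Big)(\psi)=\pm1 .
\end{equation}

Let $\kappa=(p-1)r\leq180b$. The form
\[
\hbar^\kappa\, e^{\sum\epsilon_jg_j/\hbar}\,\Theta=e^{\Phi/\hbar}\cdot\hbar^\kappa\prod_i e^{-s'_ia_i/\hbar}\,\Theta
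\]
is closed, since the $g_j$ depend only on parameters. By (\ref{exp}) its class lies in $\Lambda(\Phi)$. For $S\subset\{1,\ldots,l\}$ take the coefficient of $\prod_{j\in S}\epsilon_j$, and apply (\ref{kunneth}) and lemma \ref{fourier}. The result is
\begin{equation} \label{divisible}
\Big(\prod_{j\in S}g_j\Big)\otimes\psi\ \in\ \hbar^{|S|-\kappa}\bigotimes_e\big(\Lambda_{\alpha_e}\otimes\Lambda_{\beta_e}\big).
\end{equation}

\smallskip
{\em Step 4. Conclusion.}
Apply lemma \ref{dichotomy} to every wall, and let $P_\sigma$ be the tensor product of the forms $P_\xi$ over $\xi\in\sigma$. Let $Q_j$ be the factor of $P_\sigma$ belonging to the six walls of $g_j$. Choose six directions, one for each wall, in which the mixed derivative of $g_j$ at the origin is $1$. Let $Q'_j$ be the product of the corresponding forms $P_{\xi,X}$. Then
\[
Q_j(\,\cdot\,)=Q'_j(g_j\otimes\cdot\,)+\hbar\,Q''_j(1\otimes\cdot\,).
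\]
Here $Q''_j$ is integral on the product of the lattices $\Lambda^0$, so it extends integrally to the product of the lattices $\Lambda$. The same is true of the factors of $P_\sigma$ belonging to the remaining walls. Expand the product over $j$. The term with $Q'_j$ for $j\in S$ carries the factor $\hbar^{l-|S|}$, so (\ref{divisible}) gives $P_\sigma(\psi)\in\hbar^{l-\kappa}\oo$.

On the other hand, $\sum_\sigma P_\sigma(\psi)=\pm1$ by (\ref{trace}). So for some $\sigma$ the value $P_\sigma(\psi)$ is not in $\hbar\oo$. For this choice $l\leq\kappa$, and it contains at most $2\kappa+1$ disjoint relations.
\end{proof}

\section{Proof of theorem \ref{main}} \label{proof}

Parts (2) and (3) follow from (1). Given surfaces of total genus $g$, surger $D^4$ and the surfaces together along $g$ circles. This slices the link in a manifold with $b_2=2g$. Given $W$ as in (3), attach $2$-handles along the meridians and add a $4$-ball. The link is slice in the resulting closed manifold $N$, and $b_2(N)\leq b_2(W)$.

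Suppose then that $L_m$ is slice in $N$, which we may take to be connected, and put $b=b_2(N)$. We may assume that $m>2b$. Surgery on circles disjoint from the slices kills $H_1(N;\Bbbk)$ without changing $b$. Call the copies of $L$ {\em blocks}. All linking numbers vanish, so the homology classes of the slices are mutually orthogonal, and at most $b$ of them have nonzero square. Discard the blocks containing these, leaving $m'\geq m-b$ blocks.

Let $W$ be the exterior of the slices of the remaining copies of $U$. Its boundary is the connected sum of $k=3m'$ copies of $S^1\times S^2$. It contains $k$ standard tori, and a wedge $G$ of $k$ meridians dual to them. The curves $\gamma$ of the remaining blocks bound disjoint disks in $W$. The meridians generate $H_1(W;\Bbbk)$. By duality and an Euler characteristic count, $H_*(W,G;\Bbbk)$ is concentrated in degree $2$, where it has dimension $b$.

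A permutation module of a $p$-group has a filtration with trivial quotients. So if $(\overline W,\overline G)$ is obtained from $(W,G)$ by a tower of regular covers of $p$-power degree, with total degree $n$, then
\begin{equation} \label{covers}
H_1(\overline W,\overline G;\Bbbk)=0,\qquad b_2(\overline W)\leq\dim H_2(\overline W,\overline G;\Bbbk)\leq nb.
\end{equation}
The same then holds with rational coefficients.

The tori need not bound disjoint walls in $W$. The next lemma is the substitute. In a cover of $W$, {\em vertices} and {\em edges} are those of the preimage of $G$.

\begin{lemma} \label{retraction} \sl
There are a regular cover $W_1\to W$ of $p$-power degree $n$, an infinite cyclic cover $W_\infty\to W_1$ with an equivariant height function $h$, a set of at least $m'-b$ blocks, and a constant $c$, with the following property. For every $t$ let $\mathcal E_t$ be the set of edges of these blocks lying in $\{h\leq t-c\}$. Then there is a homomorphism from the fundamental groupoid of $\{h\leq t\}$, based at the vertices, to the free group on $\mathcal E_t$, which takes each edge in $\mathcal E_t$ to itself.
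\end{lemma}

\begin{proof}
Let $\pi^0=\pi_1W$, and let $\pi^{i+1}$ be the kernel of $\pi^i\to(H_1(\pi^i)/{\rm torsion})\otimes\Bbbk$. Let $\Gamma$ and $\Gamma_i$ be the quotients of $\pi^0$ and $\pi^i$ by $\bigcap_j\pi^j$. The image of $\pi^{i+j}$ in $H_1(\pi^i)/{\rm torsion}$ is divisible by $p^j$. Hence $H_1(\Gamma_i;{\mathbb Q})=H_1(\pi^i;{\mathbb Q})$, and $\Gamma$ is residually finite rationally solvable, with the chain $\Gamma_i$ as witness.

We use the following facts about such a finitely generated group. The ring ${\mathbb Q}\Gamma$ lies in its Linnell skew field $\mathcal D$; see \cite{Li, Ki}.
\begin{enumerate}
\item[(A)] The rank over $\mathcal D$ of a matrix over ${\mathbb Q}\Gamma$ is the limit of its normalized ranks on ${\mathbb Q}[\Gamma/\Gamma_i]$ \cite{Lu}.
\item[(B)] Let $\Delta\subset\Gamma$ be a subgroup and $\mathcal D_\Delta\subset\mathcal D$ the skew field it generates. Representatives of distinct cosets $\Delta g$ are left linearly independent over $\mathcal D_\Delta$ \cite{Li}.
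\item[(C)] Suppose that a map of finitely generated free ${\mathbb Q}\Gamma$-modules becomes onto over $\mathcal D$. Then for some $i$ and some epimorphism $\varphi\co\Gamma_i\to{\mathbb Z}$ it becomes onto over the Novikov ring of $(\Gamma_i,\varphi)$. This is \cite[Theorem 5.2]{Ki}; the finite index subgroup constructed there is a term of the given chain.
\end{enumerate}

Let $\mathcal C$ be the Cayley graph of $\Gamma$ for a finite generating family of $\pi_1W$ which includes the $k$ meridians. Let $C$ be its module of rational $1$-chains, and let $Z\subset\mathcal D\otimes C$ be the span of the cycles. It is spanned by finitely many of them, among which we include the relators of $\pi_1W$. If $\Gamma_i$ has index $n_i$, then (\ref{covers}) gives $\dim H_1(\Gamma_i;{\mathbb Q})\geq n_i(k-1-b)+1$. So by (A), the space $(\mathcal D\otimes C)/Z$ has dimension at least $k-b$. By (A) and the vanishing of $H_1$ in (\ref{covers}), it is spanned by the meridians. Choose a basis among the meridians, and call the edges of $\mathcal C$ with these labels {\em good}. At least $m'-b$ blocks have all three meridians in the basis; these are the blocks in the statement.

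The space $Z$ projects isomorphically onto the span of the edges which are not good. Apply (C) to the projection of our finite set of cycles. This gives $\Gamma_i$ and $\varphi$, and hence $W_1$ and $W_\infty$. Assign integer heights to the edges of $\mathcal C$, equivariantly with respect to $\varphi$. They agree with $h$ up to a bounded error.

Let $e$ be an edge which is not good. Modulo good edges it is a Novikov combination of cycles. Truncating this combination gives a finite cycle containing $e$, whose other edges are good or higher than $e$. So the endpoints of $e$ are joined by a path of such edges. By equivariance, we may take their heights to be within a constant $c_1$ of the height of $e$. For an integer $t$, let $\mathcal C_t$ consist of the good edges of height at most $t$ and all edges with height in $(t,t+c_1]$. By repeated replacement, the endpoints of every edge of height at most $t$ are joined in $\mathcal C_t$.

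We claim that there is a constant $c_2$ such that no cycle in $\mathcal C_t$ contains an edge of height less than $t-c_2$. By equivariance it suffices to consider one value of $t$. Let $\Delta=\ker\varphi$. The edges of $\mathcal C_t$ which are not good form finitely many $\Delta$-orbits. So there are cycles $z_1,\ldots,z_l$ in $\mathcal C_t$ such that any cycle $z$ in $\mathcal C_t$ agrees on those edges with some $\sum d_jz_j$, where $d_j\in\mathcal D_\Delta$. The difference lies in $Z$ and is supported on good edges, so it is zero. By (B), $z$ involves only $\Delta$-orbits which occur in the $z_j$. This proves the claim.

Thus each edge of $\mathcal C_t$ of height less than $t-c_2$ separates its component. The reduced word in these edges read along a path in $\mathcal C_t$ therefore depends only on the endpoints of the path. Since $W$ is compact, a path in $\{h\leq t\}$ between vertices lifts to a pair of vertices of $\mathcal C$ joined by edges of height at most $t+c_3$, for some constant $c_3$. Join them in $\mathcal C_{t'}$, where $t'=\lceil t+c_3\rceil$. Read off the word, pass to $\Delta$-orbits, and delete the letters outside $\mathcal E_t$. For large $c$ this is the required homomorphism.
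\end{proof}

This homomorphism may be complicated on the level sets of $h$, in a way which depends on $t$. We need to fill them in at a cost which does not.

\begin{lemma} \label{caps} \sl
For each closed oriented $3$-manifold $M$ there is a constant $c(M)$ such that every map from $M$ to a graph extends over a compact oriented $4$-manifold with boundary $M$ and $b_2\leq c(M)$.
\end{lemma}

\begin{proof}
We may assume that $M$ is connected. By \cite{Se}, $\pi_1M$ has finitely many limit group quotients such that every homomorphism to a free group factors through one of them. Also by \cite{Se}, a limit group is built from free, surface and free abelian groups by finitely many amalgamations and HNN extensions over trivial or cyclic subgroups. By the Mayer--Vietoris sequence, its third homology, which is also its third oriented bordism group, is generated by maps of $3$-tori. For each of the finitely many quotients fix a bordism over it from $M$ to a union of $3$-tori. A given map to a graph extends over one of these bordisms. On each torus it factors through a circle up to homotopy, so it extends over $T^2\times D^2$.
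\end{proof}

We return to the proof of the theorem. Choose a hypersurface $Y\subset W_1$ dual to $\varphi$, meeting $\partial W_1$ in $2$-spheres dual to edges. Here and below we use topological transversality \cite[Section 9.5]{FQ}. Let $t$ be a large power of $p$, and let $W_t\subset W_\infty$ be the region between a lift of $Y$ and its $t$-th translate. It is the $t$-fold cyclic cover of $W_1$, cut along a copy of $Y$. By (\ref{covers}),
\[
b_2(W_t)\leq ntb+O(1),
\]
where $O(1)$ denotes a quantity bounded independently of $t$.

Let $\mathcal E$ be the set of edges of the blocks in lemma \ref{retraction} with heights in $[c',t-c']$, for a large constant $c'$. The lemma gives a homomorphism from the fundamental groupoid of $W_t$ to the free group on $\mathcal E$, which is the identity on $\mathcal E$. Attach $3$-handles to $W_t$ along the boundary spheres of the two copies of $Y$, and along spheres dual to all remaining edges outside $\mathcal E$. This does not change the fundamental group or increase $b_2$. The boundary now consists of two copies of a fixed closed manifold $\widehat Y$, and of connected sums of copies of $S^1\times S^2$. The latter contain a standard torus $T_e$ for each $e\in\mathcal E$.

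Whenever all six edge ends of a block at a vertex belong to edges in $\mathcal E$, retain the lifts at this vertex of the twenty disks bounded by the curves $\gamma$ of the block. For large $c'$ they lie in $W_t$. Map the boundary components other than the copies of $\widehat Y$ to the wedge of circles indexed by $\mathcal E$. Namely, a thin collar of $T_e$ goes once around the circle $e$, and the rest goes to the base point. Send the retained disks to the base point too. They are disjoint and embedded, so they create no new loops. This map agrees with the homomorphism above, and hence it extends over the whole manifold.

Fill in the two copies of $\widehat Y$ using lemma \ref{caps}. We get a manifold $W'$ with $b_2(W')\leq ntb+O(1)$ and a map to the wedge of circles. Take transverse preimages of the midpoints of the circles, and discard closed components. This gives disjoint walls bounded by the tori $T_e$, and they miss the retained disks. So each retained disk provides a relation.

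Consider any choice, and one of the blocks in lemma \ref{retraction}. The block has $3nt-O(1)$ edges in $\mathcal E$, incident to at most $nt+O(1)$ vertices. At all but $O(1)$ of these vertices, every three of its six ends form a relation. If $d$ of the six are chosen, they contain $\lfloor d/3\rfloor\geq(d-2)/3$ disjoint relations. Each edge contributes one chosen end, so the block provides at least $nt/3-O(1)$ disjoint relations in the choice. Proposition \ref{estimate} now gives
\[
(m'-b)\,\frac{nt}{3}\ \leq\ 360\,ntb+O(1).
\]
Letting $t\to\infty$ we get $m-2b\leq m'-b\leq1080\,b$. This proves theorem \ref{main}. \qed

\section{Universal surgery models} \label{models}

The classical universal models are thickenings of $S^2\vee S^2$-like capped gropes \cite{FQ}. Their boundaries are the zero-framed surgeries on the links $\{$Wh(Bing(Hopf))$\}$, ramified Whitehead doubles of iterated ramified Bing doubles of the Hopf link. The $1/2$-$\pi_1$-null models of \cite{FK} correspond in the same way to the links $\{$Wh(Bing(Wh))$\}$, in which the Whitehead link replaces the Hopf link. It was asked in \cite{FK} whether the latter problems can be reduced further to $\pi_1$-null ones, which are solvable. The following result shows how far they are from being solvable.

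\begin{thm} \label{universal} \sl
In each of the families {\rm $\{$Wh(Bing(Hopf))$\}$} and {\rm $\{$Wh(Bing(Wh))$\}$}, finite split unions have arbitrarily large topological genus. In particular, $g_4$ is unbounded on Whitehead doubles of links with vanishing linking numbers.
\end{thm}

\begin{proof}
Consider the surgery problem of the good boundary link $L_m$. By \cite[Sections 2.4, 5.1]{FQ}, its kernel is represented by disjoint classical models. The proof of \cite[Theorem 1]{FK} replaces each of these by a manifold with the same boundary and first homology, whose kernel is represented by disjoint $1/2$-$\pi_1$-null models. So for either family there is a manifold $M$, bounded by the zero-framed surgery on $L_m$, with $H_1(\partial M)\cong H_1(M)$, and containing a boundary connected sum $M_0$ of models with $H_2(M_0)\cong H_2(M)$. The boundary of $M_0$ is the zero-framed surgery on a split union $L'$ of links in the family, and $H_1(\partial M_0)\cong H_1(M_0)$.

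Suppose that $L'$ bounds disjoint surfaces of total genus $g$. Surger them to disks as in section \ref{proof}, and let $W_0$ be the exterior of the disks. Then $\partial W_0=\partial M_0$, the group $H_1(W_0)$ is generated by the boundary, and $\chi(W_0)=\chi(M_0)-b_2(M_0)+2g$. Replace $M_0$ by $W_0$ in $M$. By the Mayer--Vietoris sequence, the first homology of the result is generated by the meridians of $L_m$. Its Euler characteristic is $1-23m+2g$.

Attach $2$-handles along the meridians and add a $4$-ball. This gives a closed manifold with $H_1=0$ and $b_2=2g$ in which $L_m$ is slice. By theorem \ref{main}, $g_4(L')\geq m/2164$.
\end{proof}

The argument does not single out an individual link in these families. It also gives nothing for knots, since the walls come from a large number of independent meridians. Whether a knot lying in every term of the solvable filtration must be topologically slice is not decided here.

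\end{document}
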